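\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tP}{\widetilde{\PP}}
\newcommand{\E}{\mathrm{E}}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
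\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Quartic double solids and a Lagrangian fibration of type $\E_7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The intermediate Jacobians of the hyperplane sections of a cubic fourfold form an algebraic
integrable system, which Laza, Sacc\`a and Voisin compactified to a hyperk\"ahler tenfold.
This system is governed by the root system $\E_6$. We show that it has a counterpart of type $\E_7$.
Among quartic double fourfolds with factorial nodal hyperplane sections, we single out the only
family to which the construction can apply. For its general member, the intermediate Jacobians
compactify to a singular irreducible symplectic variety of dimension $8$ with $b_2=15$ and a
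Lagrangian fibration over $\PP^4$. The inverse Radon transform of this fibration has full support,
so the fibration does not arise from a linear system of curves on any surface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

The lines on a del Pezzo surface of degree $3$, $2$ or $1$ are permuted by the Weyl group of
$\E_6$, $\E_7$ or $\E_8$. In degree $3$, the surface is a linear section of a cubic fourfold, and
the threefolds in between carry an algebraic integrable system. Indeed, Donagi and Markman
\cite{DM} showed that the intermediate Jacobians of the hyperplane sections of a cubic fourfold
form a Lagrangian fibration over an open subset of $\PP^5$. Laza, Sacc\`a and Voisin \cite{LSV}
compactified it to a hyperk\"ahler tenfold. Over a line in $\PP^5$ the threefolds share a cubic
surface, and the differences of its $27$ lines give sections of the fibration. In this sense the
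fibration is of type $\E_6$.

The other classical Lagrangian fibrations over projective space consist of Jacobians or Prym
varieties of curves on K3 or abelian surfaces. There the base points of a pencil take the place of
the $27$ lines, and the root systems are of classical type. This leads to the following problem,
which to our knowledge has remained open.

\begin{question*}
Does the Laza--Sacc\`a--Voisin fibration have a counterpart of type $\E_7$?
\end{question*}

The natural candidates are the quartic double fourfolds, i.e.~the double covers
$Y=\{w^2=F\}$ of $P=\PP^4$ branched along a quartic. Their hyperplane sections $Y_h$ are
parametrized by the dual space $B=P^\vee$. If $Y$ is smooth, then the intermediate Jacobians have
dimension $10$ while $B$ has dimension $4$, so they cannot form an integrable system. We answer
the question affirmatively by using the singular fourfolds
\begin{equation}\label{eq:Y}
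Y\colon\quad w^2=x_1x_2x_3x_4+x_0^2\,q(x_0,\dots,x_4),
\end{equation}
where $q$ is a general quadratic form. A general section $Y_h$ has six nodes. We write $\tY_h$ for
their blow-up.

\begin{introthm}[Theorems \ref{thm:X} and \ref{thm:singular}]\label{thm:A}
The intermediate Jacobians of the threefolds $\tY_h$ are the general fibers of a Lagrangian
fibration $f\colon X\to B\cong\PP^4$, where $X$ is a projective $\Q$-factorial terminal irreducible
symplectic variety of dimension $8$. The smooth locus of $X$ is simply connected, $b_2(X)=15$, and
the discriminant divisor of $f$ is irreducible of degree $36$. The variety $X$ is singular.
\end{introthm}

The two fibrations compare as follows.
\begin{center}
\begin{tabular}{l c c c c}
\toprule
fourfold & root system & base & degree of the discriminant & $b_2$\\ \midrule
cubic & $\E_6$ & $\PP^5$ & $48$ & $24$\\
\eqref{eq:Y} & $\E_7$ & $\PP^4$ & $36$ & $15$\\
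\bottomrule
\end{tabular}
\end{center}

Our second result makes the type of $f$ precise. It involves only the local system $V$ of rational
first cohomology groups of the smooth fibers, so it is unaffected by isogenies and by passing to
torsors. For a line $\ell\subset B$ we denote by $j$ the inclusion into $\ell$ of the complement of
the discriminant.

\begin{introthm}[Proposition \ref{p:radon}, Corollary \ref{cor:surface} and Theorem \ref{thm:weyl}]
\label{thm:B}
As $\ell$ ranges over the general lines in $B$, the local system $H^1(\ell,j_*V)$ is the sum of a
constant local system of rank $13$ and a local system of rank $7$ with monodromy group $W(\E_7)$.
The inverse Radon transform of $V$ has support $P$. In particular, $V$ does not occur in the
cohomology of a linear system of curves on a surface.
\end{introthm}

Finally, the equation \eqref{eq:Y} is forced.

\begin{introthm}[Theorem \ref{thm:unique}]\label{thm:C}
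Let $\{w^2=F\}$ be a quartic double fourfold whose general hyperplane section is nodal and
factorial. If the construction of Donagi and Markman yields a generically non-degenerate two-form on
the family of intermediate Jacobians, then $F=l_1l_2l_3l_4+x_0^2q$ for linear forms
$x_0,l_1,\dots,l_4$ and a quadratic form $q$.
\end{introthm}

The reason is that $H^{2,1}(\tY_h)$ is the space of quadrics through the nodes. For \eqref{eq:Y}
this space consists of the multiples of $x_0$, and is therefore the tangent space of $B$ at $h$.
Most of our work goes into the degenerate sections, and into the integral monodromy, which controls
both the fundamental group of the smooth locus of $X$ and the Weyl group.

We do not claim that the deformation type of $X$ is new, see Remark \ref{rem:enriques}, and we leave
the case $\E_8$ open.

\subsection{Relation to other works}
The two-form is that of \cite{DM}, in the version of \cite[\S 1]{LSV}. The passage from a
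compactification in codimension one to a symplectic variety by the minimal model program is due to
Sacc\`a \cite{Sac}. The Hodge theory of nodal double solids goes back to Clemens \cite{Cle}, and the
relation between pencils of del Pezzo surfaces and Weyl group covers to Kanev \cite{Kan}.

Intermediate Jacobians of other Fano varieties form integrable systems as well if one fixes a
hyperplane section and varies the Fano variety, see \cite{IM} and, for a compactification, \cite{LLX}.
The base is then a moduli space rather than a linear system. Singular symplectic varieties fibered in
Prym varieties over a linear system were constructed, for example, in \cite{MT,ASF}.

The groups $H^1(\ell,j_*V)$ are used by Fu, Wang and Zheng \cite{FWZ} in their study of hyperk\"ahler
fourfolds. The inverse Radon transform of a Lagrangian fibration appears in \cite{JS} as a tool for
the classification of hyperk\"ahler manifolds, and Question 2 there asks whether it recovers a
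surface. Theorem \ref{thm:B} gives a negative answer for irreducible symplectic varieties of
dimension $8$.

\subsection{Structure}
Section \ref{s:double} contains the Hodge theory of quartic double solids, the proof of Theorem
\ref{thm:C} and the geometry of the fourfold \eqref{eq:Y}. In Section \ref{s:monodromy} we
determine the monodromy of its hyperplane sections and prove Theorem \ref{thm:B}. Theorem
\ref{thm:A} is proved in Section \ref{s:compact}. A determinantal example, introduced in Section
\ref{s:double}, returns at the end to locate singular points of $X$.

\subsection{Notation}
\begin{itemize}
\item We work over $\C$. Homology and cohomology have rational coefficients unless stated otherwise,
and $e(-)$ is the topological Euler number.
\item $h\in B$: a hyperplane in $P$, or a linear form defining it.
\item $(-)^-$: the anti-invariant part under the involution $w\mapsto -w$.
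\item Irreducible symplectic variety: a normal projective variety with canonical singularities and a
symplectic form on its smooth locus, whose pullback generates the algebra of reflexive forms on every
finite quasi-\'etale cover.
\end{itemize}

\section{Quartic double solids and double fourfolds}\label{s:double}

\subsection{Nodal quartic double solids}
Let $Z$ be the double cover of $\PP^3$ branched along a quartic surface whose singular locus $\Sigma$
consists of $\mu$ nodes. Let $\tZ$ be the blow-up of $Z$ at its nodes. It is rationally connected,
and its exceptional divisors are smooth quadrics. The number $d=h^1(\cI_\Sigma(2))$ is the defect of
$Z$, and $Z$ is factorial if $d=0$. The following is essentially contained in \cite{Cle}.

\begin{lem}\label{lem:hodge}
For $k\in\{-1,0\}$ there are isomorphisms
\[
H^0(\PP^3,\cI_\Sigma(k+2))\cong H^1(\tZ,\Omega^2_{\tZ}(k)),
\]
compatible with multiplication by linear forms. Moreover, $h^{2,1}(\tZ)=10-\mu+d$ and
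$b_2(\tZ)=1+\mu+d$.
\end{lem}

\begin{proof}
Let $\pi\colon\tP\to\PP^3$ be the blow-up of $\Sigma$, with exceptional divisor $E$ and hyperplane
class $H$. Then $\tZ$ is the double cover of $\tP$ branched along a smooth K3 surface
$C\in|4H-2E|$. Hence
\[
H^1(\tZ,\Omega^2(k))=H^1\big(\Omega^2_{\tP}(kH)\big)\oplus
H^1\big(\Omega^2_{\tP}(\log C)((k-2)H+E)\big).
\]
We have $\pi_*\Omega^2_{\tP}=\Omega^2_{\PP^3}$ and $R^1\pi_*\Omega^2_{\tP}=0$. By Bott's formula,
$\Omega^2_{\tP}(mH)$ therefore has no $H^0$ and no $H^1$ for $m\leq 2$. The same holds for
$\Omega^2_{\tP}(mH-E)$, because on each component of $E$ the bundle $\Omega^2_{\tP}$ is an extension
of $\cO(-3)$ by $\Omega^1_{\PP^2}(1)$. So the first summand vanishes, and the exact sequence
\[
0\to\Omega^2_{\tP}(\log C)((k-2)H+E)\to\Omega^2_{\tP}((k+2)H-E)\to\Omega^2_C((k+2)H-E)\to 0
\]
identifies the second one with $H^0(C,(k+2)H-E)=H^0(\cI_\Sigma(k+2))$. This gives $h^{2,1}$, and
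$b_2$ follows from $e(\tZ)=-16+4\mu$.
\end{proof}

If $d=0$, then $H^2(\tZ)$ is spanned by $H$ and the exceptional quadrics. Since $H^3(\tP)=0$, it
follows that
\begin{equation}\label{eq:anti}
IH^3(Z)^-=H^3(\tZ),\qquad IH^k(Z)^-=0\quad\text{for }k\neq 3.
\end{equation}
We also need a standard comparison between the smoothing and the blow-up of nodes. It applies to
compact threefolds and to Milnor fibers alike.

\begin{lem}\label{lem:surgery}
Let $M$ be a smoothing of a threefold $M_0$ with $k$ nodes, with disjoint vanishing spheres
$\delta_1,\dots,\delta_k$, and let $\widetilde M_0$ be the blow-up of the nodes.
\begin{enumerate}[label=\roman*)]
\item $H_3(\widetilde M_0)\cong\langle\delta_1,\dots,\delta_k\rangle^\perp/
\langle\delta_1,\dots,\delta_k\rangle$.
\item Suppose that $H_2(M,\Z)$ is torsion-free and that intersection with the $\delta_i$ maps
$H_3(M,\Z)$ onto $\Z^k$. Then $H_2(\widetilde M_0,\Z)$ is torsion-free.
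\end{enumerate}
\end{lem}

\begin{proof}
The complement $M'$ of the spheres in $M$ is homeomorphic to the complement of the exceptional
quadrics in $\widetilde M_0$. With integral coefficients, the Thom isomorphisms read
\[
H_i(M,M')=H_{i-3}(S^3)^k,\qquad H_i(\widetilde M_0,M')=H_{i-2}(\PP^1\times\PP^1)^k.
\]
Thus $H_3(M')$ is the orthogonal complement of the $\delta_i$ in $H_3(M)$, and it surjects onto
$H_3(\widetilde M_0)$. The kernel is spanned by the circle bundles over the rulings of the quadrics,
which are the classes $\pm\delta_i$. This proves i). Under the assumptions of ii), $H_2(M',\Z)$
injects into $H_2(M,\Z)$, and $H_2(\widetilde M_0,\Z)$ is an extension of a subgroup of $\Z^k$ by
$H_2(M',\Z)$.
\end{proof}

\subsection{The two-form on the family of intermediate Jacobians}
Let $\tY$ be a smooth projective fourfold, $H$ a line bundle on it, and $U\subset|H|$ an open set of
smooth rationally connected members. Let $\cJ_U\to U$ be the family of their intermediate Jacobians.
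For a member $M$, the exact sequence
\[
0\to\Omega^2_M(-H)\to\Omega^3_{\tY}|_M\to\Omega^3_M\to 0
\]
shows that each $\eta\in H^{3,1}(\tY)$ restricts to a class $\eta_M\in H^1(M,\Omega_M^2(-H))$. The
Abel--Jacobi map of a rationally connected threefold is surjective, so the following applies.

\begin{thm}[{\cite{DM}, \cite[Lemma 1.1 and Theorem 1.2]{LSV}}]\label{thm:LSV}
Each $\eta\in H^{3,1}(\tY)$ gives a closed holomorphic two-form $\sigma$ on $\cJ_U$ with the following
properties.
\begin{enumerate}[label=\alph*)]
\item The fibers are isotropic. The induced map from $T_MU\subset H^0(M,H)$ to $H^{2,1}(M)$ is
multiplication by $\eta_M$.
\item The form extends holomorphically to any smooth projective compactification of $\cJ_U$, where it
is the image of $\eta$ under an algebraic correspondence.
\end{enumerate}
\end{thm}

We apply this to a quartic double fourfold $Y$ with nodal general hyperplane section, and to a
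resolution $\tY$ which restricts to the blow-up of the nodes on that section.

\begin{thm}\label{thm:unique}
Suppose that the general hyperplane section of $Y=\{w^2=F\}$ is nodal and factorial, and that $\sigma$
is generically non-degenerate for some $\eta$. Then $F=l_1l_2l_3l_4+x_0^2q$ for linear forms
$x_0,l_1,\dots,l_4$ and a quadratic form $q$.
\end{thm}

\begin{proof}
Let $h$ be general. The fibers of $\cJ_U$ are isotropic. The square of $\sigma$ can be non-zero only if
they have positive dimension, since $B$ has no holomorphic two-form. For the same reason the zero
section is isotropic, by Theorem \ref{thm:LSV} b). Hence the fibers have dimension $4$ and
$\eta_{\tY_h}\neq0$. By Lemma \ref{lem:hodge}, $Y_h$ has six nodes, they lie in a plane, and they lie on
no conic in that plane. They form the intersection of $h$ with the one-dimensional part $\Gamma$ of the
singular locus.

We claim that $\Gamma$ lies in a hyperplane. Parametrize it near the six points by curves $\gamma_i(s)$
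in $\C^5$. Define $s_i(h)$ by $h(\gamma_i(s_i))=0$, and put $p_i=\gamma_i(s_i)$ and
$t_i=\gamma_i'(s_i)$. The derivative of $s_i$ in the direction of a linear form $m$ is
$-m(p_i)/h(t_i)$. Choose a linear form $x=x(h)$, holomorphic in $h$ and not proportional to $h$, which
vanishes at all $p_i$. Differentiating $x(p_i)=0$ gives
\[
(\partial_mx)(p_i)=c_i\,m(p_i),\qquad c_i=x(t_i)/h(t_i).
\]
So the $p_i$ are eigenvectors, with eigenvalues $c_i$, of the transpose of $m\mapsto\partial_mx$. As they
lie on no conic, four of them are in general position in their plane. Hence all $c_i$ equal the same
function $c$. After replacing $x$ by $x-ch$, we have $x(t_i)=0$ and $(\partial_mx)(p_i)=0$. Thus
$\partial_mx=\alpha(m)x+\beta(m)h$. Differentiating $x(t_i)=0$ shows that $\beta(m)$ is a multiple of
$m(p_i)$ for every $i$. Therefore $\beta=0$, and the hyperplane $\{x=0\}$ does not depend on $h$. We call
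it $\{x_0=0\}$.

The plane quartic $\{F=x_0=h=0\}$ is singular at six points which lie on no conic. It is therefore
reduced, and consists of four lines in general position. Consequently
\[
F=l_1l_2l_3l_4+x_0g+x_0^2q,
\]
where $g$ is a cubic form on $\{x_0=0\}$ which vanishes on the six lines $\{l_i=l_j=0\}$. These lines lie
on no quadric surface. So the cubics containing them inject into the four-dimensional space of plane
cubics through the six nodes, and are spanned by the products $l_il_jl_k$. We can thus absorb $g$ by adding
multiples of $x_0$ to the $l_i$.
\end{proof}

\subsection{The tetrahedral fourfold}\label{ss:tetra}
From now on $Y$ is given by \eqref{eq:Y} with $q$ general, and $Q=\{F=0\}\subset P$ is its branch quartic.
By Sard's theorem, applied to the coefficient of $x_0^4$, the affine part $Y^\circ=\{x_0\neq0\}$ is smooth.
Along $x_0=0$ we have $dF=d(x_1x_2x_3x_4)$. So the singular locus of $Y$ is the union $\Gamma$ of the six
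lines
\[
L_{ij}=\{x_0=x_i=x_j=0\},\qquad 1\leq i<j\leq4,
\]
which are the edges of a tetrahedron. In particular, $Q$ is irreducible. We call the four vertices and the
twelve \emph{pinch points} $\Gamma\cap\{q=0\}$ the \emph{special points}. In suitable local coordinates, $Y$
is given by
\[
uv=x_1x_2x_3,\qquad w^2=x_1x_2+zx_0^2,\qquad uv=x_1x_2
\]
at a vertex, at a pinch point and at any other point of $\Gamma$, respectively.

Let $\tY$ be obtained by blowing up the six lines one after the other. The last two singularities are
resolved by a single blow-up. At a vertex, the blow-up of $(u,v,x_1,x_2)$ has two smooth charts and two
charts of the form $\{uv=x_2x_3\}\times\C$. These are singular exactly along the strict transforms of the
other two edges, which are disjoint. Hence $\tY$ is smooth, the fibers of $\tY\to Y$ have dimension at most
$2$, and each exceptional divisor is birational to a quadric surface bundle over a line.

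\begin{prop}\label{p:K3}
We have $h^{3,1}(\tY)=1$ and $e(Y)=22$. The transcendental part of $H^4(\tY)$ is a Tate twist of that of a
K3 surface $S$. For very general $q$ it has rank at least $13$.
\end{prop}

\begin{proof}
After rescaling $x_1$ and $x_4$, we can write $q=x_4^2+x_4l+q'$ with $l$ and $q'$ independent of $x_4$. Put
$x_0=1$ and $2z=x_1x_2x_3+l$. In the coordinates $u,v=w\pm(x_4+z)$ we get
\[
Y^\circ=\{uv=q'-z^2\}\subset\Aa^2\times\Aa^3.
\]
The surface $S^\circ=\{q'=z^2\}\subset\Aa^3$ is the affine part of
\[
\overline S=\{x_0^2y=x_1x_2x_3,\ (y+l)^2=4q'\}\subset\PP^4.
\]
This is a general quadric section of a cubic threefold which is singular along three lines, with
transversal type $\mathrm A_1$. So $\overline S$ has six nodes, and its minimal resolution $S$ is a K3
surface. The complement of $S^\circ$ in $S$ consists of three conics and six exceptional curves, meeting in
twelve points. Hence $e(S^\circ)=24-(18-12)=18$.

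The fixed locus of the $\C^*$-action $(tu,t^{-1}v)$ on $Y^\circ$ is $S^\circ$, so $e(Y^\circ)=18$. The divisor
$Y\setminus Y^\circ=\{w^2=x_1x_2x_3x_4\}$ is toric with four fixed points. Thus $e(Y)=22$.

The divisor $\{u=0\}\cong S^\circ\times\Aa^1$ has complement $\C^*\times\Aa^3$ in $Y^\circ$. So the Gysin map
is an isomorphism $H^2(S^\circ)(-1)\cong H^4(Y^\circ)$ of mixed Hodge structures. The lowest weight part of
$H^4(Y^\circ)$ is the quotient of $H^4(\tY)$ by the Gysin images of $H^2$ of the desingularized components of
$\tY\setminus Y^\circ$ \cite[\S 8.2]{Del}. These components are rational threefolds, so they contribute only
classes of type $(2,2)$. This identifies the transcendental parts and gives $h^{3,1}=1$.

It remains to count moduli. The nodes of $\overline S$ span the hyperplane $\{x_0=0\}$. So $\overline S$
determines the three conics, their planes, and the three lines in which these planes meet. There is only
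one cubic through $\overline S$ which is singular along these lines. Its projective automorphism group has
dimension $3$, since its partial derivatives have three linear syzygies. Hence the surfaces $\overline S$
have $14-3=11$ moduli. By the Torelli theorem for K3 surfaces, the very general one has transcendental rank
at least $13$.
\end{proof}

Let $U\subset B$ be the open set of hyperplanes which contain no special point and are not tangent to
$Q\setminus\Gamma$. For $h\in U$, the threefold $Y_h$ has exactly six nodes, and its preimage $\tY_h$ in
$\tY$ is their blow-up. The nodes are the vertices of a complete quadrilateral in the plane $\{x_0=h=0\}$,
so they lie on no conic. By Lemma \ref{lem:hodge}, $Y_h$ is factorial and
\begin{equation}\label{eq:x0}
H^1(\tY_h,\Omega^2(-1))=\C x_0,\qquad H^{2,1}(\tY_h)=x_0\cdot H^0(h,\cO(1)).
\end{equation}
We denote by $\Lambda=H_3(\tY_h,\Z)$ and $V=H^3(\tY_h)$ the resulting local systems of rank $8$ on $U$.

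\begin{ex}\label{ex:symmetroid}
Let $A=(a_{ij})$ be a general symmetric $4\times4$ matrix with zero diagonal. Then
\[
\det\big(\diag(x_1,\dots,x_4)+x_0A\big)=x_1x_2x_3x_4+x_0^2q_A,
\]
where $q_A=-a_{12}^2x_3x_4$ on $L_{12}$, and similarly on the other edges. A general hyperplane $h$ gives a
web of quadrics, and we claim that this web is transversal to the stratification by rank. Its affine part is
a general translate of a fixed three-dimensional space of diagonal matrices, so there the claim follows from
Sard's theorem. Along $x_0=0$, the determinant surface is smooth at the matrices of rank $3$ and has nodes at
the six matrices of rank $2$, which is equivalent to transversality.

The locus of rank at most $2$ has degree $10$. So the determinant surface has exactly four further nodes
$p_1,\dots,p_4$. This locus is also arithmetically Cohen--Macaulay, with ideal generated by cubics. Hence the
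ten nodes lie on no quadric. In particular, $p_1,\dots,p_4$ are not coplanar.
\end{ex}

\section{Monodromy of the hyperplane sections}\label{s:monodromy}

\subsection{The discriminant}
The complement of $U$ is the union of the dual variety $\Delta$ of $Q$ and the sixteen hyperplanes dual to the
special points.

\begin{prop}\label{p:discriminant}
The variety $\Delta$ is an irreducible hypersurface of degree $36$. The monodromy of $V$ around $\Delta$ is the
Picard--Lefschetz transformation in one vanishing cycle. Around the sixteen hyperplanes it is trivial.
\end{prop}

\begin{proof}
The variety $\Delta$ is irreducible, and it is not a hyperplane by biduality. The local equations of Section
\ref{ss:tetra} show that the general section through a pinch point has singularities
$\mathrm A_2+5\mathrm A_1$, and the general section through a vertex has singularities
$\mathrm D_4+3\mathrm A_1$. If $\Delta$ is a hypersurface, then by biduality its general point gives seven
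nodes, and the monodromy is as stated.

A quartic double solid with isolated singularities has Euler number $-16$ plus the sum of the Milnor numbers.
This is $-10$ over $U$, and $-9$ in each of the three cases above. The base locus of a general pencil is a smooth
del Pezzo surface of degree $2$, with Euler number $10$. If the pencil meets $\Delta$ in $N$ points, then
Proposition \ref{p:K3} gives
\[
22+10=2\cdot(-10)+16+N.
\]
Thus $N=36$.

Now consider a small disc transversal to one of the sixteen hyperplanes at a general point. Let $M_0$ be the
intersection of a nearby section with a Milnor ball around the special point. It has $k=1$ or $k=3$ nodes.
Outside the ball, the blown-up family is trivial over the disc. So the variation of the monodromy factors through
$H_3(\widetilde M_0)$, and it suffices to show that this group vanishes.

The smoothing $M$ of $M_0$ is the Milnor fiber of $\mathrm A_2$ or $\mathrm D_4$. So $H_3(M)$ has dimension $k+1$
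and its intersection form is non-zero. The $k$ spheres are part of a distinguished basis, and they span an
isotropic hyperplane. This hyperplane is not contained in the radical, because a non-zero alternating form has rank
at least $2$. It is therefore its own orthogonal complement, and Lemma \ref{lem:surgery} i) gives
$H_3(\widetilde M_0)=0$.
\end{proof}

Hence $V$ extends to a polarized variation of Hodge structures on $B\setminus\Delta$.

\subsection{Vanishing cycles}
Since $Y$ is singular, the Lefschetz theorems do not directly give information over $\Z$. We obtain it by varying
$q$ as well.

\begin{prop}\label{p:vanishing}
For $h\in U$, the groups $H_2(\tY_h,\Z)$ and $\Lambda$ are torsion-free. The vanishing cycles of paths in $U$ which
end at general points of $\Delta$ are conjugate up to sign, and they generate $\Lambda$.
\end{prop}

\begin{proof}
We may assume that $(q,h)$ is general. Write $Y_h^\circ$ for the affine part of $Y_h$. Its complement $D$ in $\tY_h$
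is the union of the six exceptional quadrics and the minimal resolution of the rational surface $Y_h\cap\{x_0=0\}$.
The latter meets each quadric transversally in a conic, on which a ruling has degree $1$. By Mayer--Vietoris,
$H^3(D,\Z)=0$ and $H^4(D,\Z)=\Z^7$. Duality gives exact sequences
\begin{equation}\label{eq:affine}
H_3(Y_h^\circ,\Z)\to\Lambda\to0,\qquad H_2(Y_h^\circ,\Z)\to H_2(\tY_h,\Z)\to\Z^7.
\end{equation}

The variety $Y_h^\circ$ is the zero fiber of the polynomial $g=w^2-F|_h$ on $\Aa^4$. The fiber over $c\in\C$ is
obtained by replacing $q$ by $q+cx_0^2$. This changes neither the six nodes nor their tangent cones. So $g$ has a
proper compactification over $\C$ which is smooth along a relative normal crossing boundary. Since the affine-linear
part of $q$ is general, the critical points of $g$ are non-degenerate with distinct values. It follows that $\Aa^4$ is
obtained from $Y_h^\circ$, up to homotopy, by attaching $4$-cells along the vanishing spheres of $g$. Thus
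$H_2(Y_h^\circ,\Z)=0$, and these spheres generate $H_3(Y_h^\circ,\Z)$. By \eqref{eq:affine}, they generate $\Lambda$
and $H_2(\tY_h,\Z)$ is torsion-free. By Poincar\'e duality, $\Lambda$ is torsion-free too.

It remains to compare the two kinds of vanishing cycles. Let $\cB$ be the space of all pairs $(q,h)$ such that $h$
contains no vertex and $q$ does not vanish on $\Gamma\cap h$. Let $\cD\subset\cB$ be the locus where $Y_h^\circ$ is
singular. It is irreducible, because a singularity at a given affine point of $h$ imposes four independent
affine-linear conditions on $q$. So the vanishing cycles of paths which end at seven-nodal sections are conjugate up to
sign under $\pi_1(\cB\setminus\cD)$. By the previous paragraph, they generate $\Lambda$.

Over a dense Zariski-open set of forms $q$, the pair $(\cB,\cD)$ is a stratified fiber bundle. Over this set, the
subgroups $\Lambda_0\subset\Lambda$ generated by the vanishing cycles of paths with constant $q$ form a local subsystem.
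Removing a proper closed subvariety induces a surjection on fundamental groups, so $\Lambda_0$ is invariant under
$\pi_1(\cB\setminus\cD)$. It contains one vanishing cycle by Proposition \ref{p:discriminant}, and hence all of them.
So $\Lambda_0=\Lambda$. The conjugacy under $\pi_1(U)$ follows from the irreducibility of $\Delta$.
\end{proof}

\begin{cor}\label{cor:irreducible}
The vanishing cycles are primitive, the coinvariants of $\pi_1(U)$ in $\Lambda$ vanish, and $V$ is absolutely
irreducible.
\end{cor}

\begin{proof}
A vector whose conjugates generate $\Lambda$ is primitive. As $\Lambda$ is unimodular, each vanishing cycle $\delta$
then lies in the image of $T_\delta-1$, where $T_\delta$ is its Picard--Lefschetz transformation. This gives the second
claim. A non-zero invariant subspace of $\Lambda\otimes\C$ is not orthogonal to all $\delta$. So it contains one of them,
and hence all.
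\end{proof}

\subsection{The Radon transform and the Weyl group}
Let $P\xleftarrow{a}I\xrightarrow{b}B$ be the incidence correspondence, and put $\Rad(K)=Rb_*a^*K[3]$. We use the
following theorem of Brylinski \cite{Bry}. If $K$ is perverse, then ${}^p\mathcal H^i\Rad(K)$ is constant for $i\neq0$.
Moreover, ${}^p\mathcal H^0\Rad$ is an equivalence between the categories of perverse sheaves on $P$ and on $B$, each
taken modulo constant perverse sheaves.

Let $\cL$ be the anti-invariant part of the direct image of $IC_Y$ on $P$. It is the intersection complex of a
non-trivial local system of rank one on $P\setminus Q$, so it is simple and has support $P$. For a general line
$\ell\subset B$, let $R_\ell\subset Y$ be the base locus of the corresponding pencil. It is a smooth del Pezzo surface of
degree $2$, disjoint from $\Gamma$.

\begin{prop}\label{p:radon}
We have $\Rad(\cL)=IC(B,V)$ and $\dim IH^1(B,V)=13$. For general $\ell$ there is an isomorphism, compatible with parallel
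transport,
\begin{equation}\label{eq:line}
H^1(\ell,j_*V)\cong IH^1(B,V)\oplus H^2(R_\ell)^-.
\end{equation}
\end{prop}

\begin{proof}
By Brylinski's theorem and the decomposition theorem \cite{BBD}, $\Rad(\cL)$ is the sum of one simple perverse sheaf and
of shifted constant sheaves. Its stalk at a general point is $IH^*(Y_h)^-$, which is $V$ by \eqref{eq:anti}. Since $V$ is
irreducible of rank $8$, there are no constant summands, and $\Rad(\cL)=IC(B,V)$.

As $a$ is a $\PP^3$-bundle, taking cohomology gives
\[
IH^k(B,V)=\bigoplus_{i=0}^3IH^{k+3-2i}(Y)^-.
\]
The case $k=-1$ shows that $IH^0(Y)^-=IH^2(Y)^-=0$. Hence $IH^1(B,V)=IH^4(Y)^-$. By base change to $\ell$, the group
$H^1(\ell,j_*V)$ is the anti-invariant part of $IH^4$ of the blow-up of $Y$ along $R_\ell$. The blow-up formula now gives
\eqref{eq:line}.

The map $\pi_1(\ell\setminus\Delta)\to\pi_1(B\setminus\Delta)$ is surjective, so $j_*V$ has no $H^0$ and no $H^2$. Its
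Euler characteristic is $2\cdot8-36=-20$ by Proposition \ref{p:discriminant}. Since $H^2(R_\ell)^-$ has dimension $7$, we
obtain $\dim IH^1(B,V)=13$.
\end{proof}

\begin{cor}\label{cor:surface}
Let $g\colon M\to P$ be a non-surjective morphism from a smooth projective variety. Then $V$ is not a subquotient of the
local system $H^*(g^{-1}(h))$ on any dense Zariski-open subset of $B$.
\end{cor}

\begin{proof}
This local system is the generic cohomology of $\Rad(Rg_*\Q)$. The complex $Rg_*\Q$ is a sum of shifts of simple perverse
sheaves supported on $g(M)$. If $V$ occurred, then one of them would have Radon transform $IC(B,V)$ modulo constants. It
would then be isomorphic to $\cL$, whose support is $P$.
\end{proof}

After resolving base points, this applies to every linear system of curves on a surface which is parametrized by $B$. It
excludes their Jacobians, their Prym varieties, and all isogeny factors of these.

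\begin{thm}\label{thm:weyl}
The monodromy group of $H^2(R_\ell)^-$ is $W(\E_7)$.
\end{thm}

\begin{proof}
The anti-invariant lattice in $H_2(R_\ell,\Z)$ is the root lattice $\E_7$, up to sign, and its isometry group is $W(\E_7)$.
Reflections in roots which generate this lattice generate $W(\E_7)$, because a simply-laced root system consists of all
vectors of norm $2$ in its lattice. So it suffices to show that the lattice is generated by vanishing cycles.

Fix a general $h\in U$, and let $Z^+$ be a small resolution of $Y_h$. It is a compact complex manifold, and $\tY_h$ is its
blow-up along six rational curves. Lemma \ref{lem:hodge} and Proposition \ref{p:vanishing} give $H_2(Z^+,\Z)\cong\Z$.
Choose a general pencil of planes in $h$, and let $Z'\to\PP^1$ be the blow-up of $Z^+$ along the base curve. Then
$H_2(Z',\Z)\cong\Z^2$, and the general fiber $R$ is one of the surfaces $R_\ell$. Near the exceptional curves of $Z^+$, the
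map is the simultaneous resolution of a surface node, and hence a submersion. So $Z'\to\PP^1$ is a Lefschetz fibration whose
singular fibers come from the tangent planes.

Let $L\subset H_2(R,\Z)$ be generated by its vanishing cycles, which are roots. Then $H_2(R,\Z)/L$ is the second homology of
the complement of a smooth fiber. As $H_1(R,\Z)=0$ and the fibration has a section, there is an exact sequence
\[
0\to H_2(R,\Z)/L\to H_2(Z',\Z)\to\Z\to0.
\]
Thus $L$ is primitive of rank $7$, and so it is the whole root lattice.
\end{proof}

\begin{rem}
The pencil in this proof has $36-2\cdot6=24$ tangent planes. It defines a cameral cover of $\PP^1$ with group $W(\E_7)$ and
$24$ branch points. As in \cite{Kan}, the five-dimensional Prym variety of this cover is isogenous to the product of the
intermediate Jacobian of $\tY_h$ with the elliptic base curve.
\end{rem}

\section{The symplectic compactification}\label{s:compact}

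\subsection{Extension in codimension one}
By Proposition \ref{p:discriminant}, $\cJ_U$ extends to a principally polarized abelian scheme $\cJ\to B\setminus\Delta$. Let
$B_1\subset B$ be the complement of the singular locus of $\Delta$. The monodromy around $\Delta$ is the transvection in a
primitive vector of a unimodular lattice. So the period map extends to a map from $B_1$ to Mumford's partial compactification
of the moduli stack, transversal to the boundary. Pulling back the universal family of rank one degenerations
\cite[\S 1]{Mum83}, as in \cite[\S 1]{LSV}, gives a projective morphism
\[
f_1\colon X_1\to B_1
\]
with the following standard properties. The variety $X_1$ is smooth. The smooth locus $G$ of $f_1$ is a semi-abelian scheme,
and $X_1\setminus G$ has codimension $2$. Transversally to $\Delta$, the family is topologically the product of a nodal
degeneration of elliptic curves with a real six-dimensional torus. Finally, the bundle $\cF$ of invariant one-forms on $G$ is
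the canonical extension of the Hodge bundle $H^{2,1}$.

Let $\eta$ span $H^{3,1}(\tY)$. By Theorem \ref{thm:LSV}, it gives a holomorphic two-form $\sigma$ on $X_1$ for which the
fibers of $G$ are isotropic. Contraction with $\sigma$ defines a map
\[
\theta\colon T_{B_1}\to\cF,
\]
and $\sigma$ is non-degenerate along a fiber of $G$ if and only if $\theta$ is an isomorphism at that point of $B_1$.

\begin{prop}\label{p:symplectic}
The map $\theta$ is an isomorphism, and $\sigma$ is a symplectic form on $X_1$.
\end{prop}

\begin{proof}
Let $\ell\subset B_1$ be a general line, and let $p\colon\tY_\ell\to\ell$ be the blow-up of $\tY$ along the rational surface
$R_\ell$. Then $H^{3,1}(\tY_\ell)$ is spanned by the pullback of $\eta$. By Zucker \cite{Zuc}, the Leray spectral sequence of
$p$ degenerates and is compatible with Hodge structures, and the part of type $(3,1)$ of
$H^1(\ell,R^3p_*\C)=H^1(\ell,j_*V_\C)$ is $H^0(\ell,\cF\otimes\Omega^1_\ell)$.

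The other two terms in degree $4$ have no classes of type $(3,1)$. Indeed, each fiber of $p$ is irreducible and birational to a
quartic double solid with rational singularities. So its desingularization has $h^{2,0}=h^{3,1}=0$, and a class on $\tY_\ell$
which vanishes on the desingularization vanishes on the fiber \cite[\S 8.2]{Del}. We obtain an isomorphism
\begin{equation}\label{eq:zucker}
\C\eta\cong H^0(\ell,\cF\otimes\Omega^1_\ell).
\end{equation}
Over $\ell\cap U$ it is given by restriction to the fibers. By Theorem \ref{thm:LSV} a), it therefore sends $\eta$ to the
restriction of $\theta$ to $T_\ell$. In particular, $\theta\neq0$.

For $h\in U$, the map $\theta_h$ is multiplication by a scalar multiple of $x_0$, by \eqref{eq:x0}. So it is either zero or an
isomorphism, and $\theta$ is generically an isomorphism. Hence there is an exact sequence
\[
0\to\cO\oplus\cO(-1)^3\xrightarrow{\ \theta\ }\cF|_\ell\otimes\Omega^1_\ell\to\mathcal T\to0
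\]
on $\ell$, with $\mathcal T$ a torsion sheaf. The first term has $h^0=1$ and $h^1=0$, and the second has $h^0=1$ by
\eqref{eq:zucker}. So $\mathcal T=0$. The zero divisor of $\det\theta$ thus misses a general line, and is empty. Therefore
$\sigma^4$ has no zeros on $G$. Since $X_1\setminus G$ has codimension $2$, it has none on $X_1$.
\end{proof}

\subsection{The symplectic variety and its second cohomology}
The first step in the next proof is the compactification argument of \cite{Sac}.

\begin{thm}\label{thm:X}
The morphism $f_1$ extends to a Lagrangian fibration $f\colon X\to B$ of a projective $\Q$-factorial terminal irreducible
symplectic variety, with $f^{-1}(B_1)=X_1$. The smooth locus $X^{sm}$ is simply connected, and $b_2(X)=15$. For very general $q$,
the Picard number of $X$ is $2$.
\end{thm}

\begin{proof}
\underline{Construction.}
Choose a smooth projective compactification $\overline X$ of $X_1$ with a morphism to $B$. The form $\sigma$ is holomorphic on
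$\overline X$. By Proposition \ref{p:symplectic}, the effective canonical divisor $\mathrm{div}(\sigma^4)$ lies over
$B\setminus B_1$, which has codimension at least $2$. By \cite[Theorem 1.8]{Bir}, a minimal model program over $B$ with scaling
terminates and contracts such a divisor. It does not change $X_1$. The result is a projective $\Q$-factorial terminal variety
$X$ on whose smooth locus $\sigma$ is symplectic.

\underline{Fundamental group.}
The group $\pi_1(\cJ_U)=\Lambda\rtimes\pi_1(U)$ surjects onto $\pi_1(X^{sm})$. The zero section extends over the simply connected
set $B_1$, so $\pi_1(U)$ maps trivially. Hence $\pi_1(X^{sm})$ is a quotient of the coinvariants of $\Lambda$. These vanish by
Corollary \ref{cor:irreducible}.

\underline{Irreducibility.}
Let $\tau$ be a reflexive two-form on $X$. It extends to a resolution \cite{GKKP}, so it is closed, and its restriction to a smooth
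fiber is a monodromy invariant class of type $(2,0)$. As $V$ is absolutely irreducible, the invariants in $\bigwedge^2V$ are spanned
by the polarization. So the fibers are isotropic for $\tau$. Contraction with $\tau$ then defines a map
$T_{B_1}\to\cF\cong T_{B_1}$, which is a scalar because $T_{\PP^4}$ is simple. After subtracting a multiple of $\sigma$, the form
$\tau$ is therefore the pullback of its restriction to the zero section. This is a holomorphic two-form on $B_1$, and so it vanishes.

By the decomposition theorem \cite{HP}, a finite quasi-\'etale cover of $X$ is a product of an abelian variety, Calabi--Yau varieties
and irreducible symplectic varieties. Since $X^{sm}$ is simply connected, the cover is trivial and there is no abelian factor. Since the
reflexive two-forms are spanned by a symplectic form, $X$ is irreducible symplectic. By \cite{Sch}, a Lagrangian fibration of such a
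variety is equidimensional. So $X\setminus X_1$ has codimension at least $2$.

\underline{Second cohomology.}
As $X$ is $\Q$-factorial with rational singularities, $H^2$ of a resolution is the direct sum of $H^2(X)$ and the span of the exceptional
divisors \cite[\S 12.1]{KM}. Thus $H^2(X)$ is the lowest weight part of $H^2(X^{sm})$. The singular locus has codimension at least $3$,
so $H^2(X^{sm})=IH^2(X)$ is pure. Hence
\[
H^2(X)=H^2(X^{sm})=H^2(X_1).
\]
By the local topology of $f_1$, the sheaf $R^kf_{1*}\Q$ is the direct image of $\bigwedge^kV$ from $B\setminus\Delta$. The terms of degree
$2$ in the Leray spectral sequence are therefore
\[
H^2(B_1)=\Q,\qquad IH^1(B_1,V)=IH^1(B,V),\qquad H^0\big(B\setminus\Delta,{\textstyle\bigwedge^2}V\big)=\Q.
\]
The differentials into the bottom row vanish because $f_1$ has a section, and the last term is spanned by an ample class. So all three
terms survive, and Proposition \ref{p:radon} gives $b_2(X)=1+13+1$.

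Finally, the correspondence of Theorem \ref{thm:LSV} b) induces a non-zero map between the simple transcendental parts of $H^4(\tY)$ and
$H^2(X)$, and hence an isomorphism. For very general $q$, these have rank at least $13$ by Proposition \ref{p:K3}. So the Picard number is at
most $2$, and equality holds because $X$ is projective and fibered.
\end{proof}

\subsection{Singular points}
We first describe $X$ over a point at which four branches of the discriminant cross.

\begin{lem}\label{lem:local}
Suppose that $\Delta=\{t_1t_2t_3t_4=0\}$ in a polydisc $\DD\subset B$ with coordinates $t_i$, and that the four vanishing cycles $\delta_i$
are linearly independent and pairwise orthogonal. Let $N\subset\Lambda$ be the saturation of $N'=\sum\Z\delta_i$. If $N\neq N'$, then $X$ is
singular.
\end{lem}

\begin{proof}
Put $T'=N'\otimes\C^*=(\C^*)^4$ and $T=N\otimes\C^*=T'/K$, where $K\cong N/N'$. Over $\DD\setminus\Delta$, the family $\cJ$ is the quotient of
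the constant family $T$ by $\Lambda/N$. By the nilpotent orbit theorem, $\gamma\in\Lambda$ acts as translation by
\[
u_\gamma(t)\prod_i\delta_i(t_i)^{\langle\gamma,\delta_i\rangle},
\]
where $u_\gamma\colon\DD\to T$ is holomorphic and each $\delta_i$ is regarded as a cocharacter.

Let $C\to\C$ be the smooth toric surface with general fiber $\C^*$ whose central fiber is an infinite chain of projective lines. The above
action extends to $(C^4|_\DD)/K$. The map $\Lambda/N\to\Z^4$ given by the $\delta_i$ is injective with finite cokernel. So, after shrinking
$\DD$, the action is free and properly discontinuous, and the quotient $X'$ is proper and equidimensional over $\DD$. This is Mumford's
construction \cite{Mum72}. Since each $\delta_i$ is primitive, $X'$ agrees with $X_1$ over $\DD\cap B_1$. Thus $X'$ and $f^{-1}(\DD)$ are normal
and isomorphic in codimension one.

An effective ample divisor on $X$ defines a Weil divisor on $X'$, which is $\Q$-Cartier because $X'$ has quotient singularities. Consider its
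pullback to $C^4|_\DD$. It has positive degree on every projective line in the $i$-th factor, since such a line moves to a curve over a general
point of $\{t_i=0\}$. So it is ample on each component $(\PP^1)^4$ of the central fiber. After shrinking $\DD$ again, the divisor is relatively
ample on $X'$. Hence $X'$ and $f^{-1}(\DD)$ are the relative Proj of the same algebra, and they are isomorphic.

At the image of a fixed point of $T'$, the space $X'$ is locally $\C^8/K$, where $K\subset(\C^*)^4$ acts with eigenvalues $k_i^{\pm1}$. This action
is faithful and contains no pseudo-reflections. So the quotient is singular if $K$ is non-trivial.
\end{proof}

To find such a point, we use the example of Artin and Mumford \cite{AM} in the following form \cite{Bea}. For a general web of quadrics in $\PP^3$,
let $\widehat Z$ be the blow-up of the ten nodes of the double solid branched along the determinant surface. Then $H^3(\widehat Z,\Z)$ has non-zero
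torsion. The webs transversal to the stratification by rank form a connected family over which $\widehat Z$ varies smoothly, so the conclusion holds
for all of them.

\begin{thm}\label{thm:singular}
For general $q$, the variety $X$ is singular.
\end{thm}

\begin{proof}
Take $A$, $h$ and $p_1,\dots,p_4$ as in Example \ref{ex:symmetroid}. Put $q_0=q_A+hm$, where $m$ is a linear form which vanishes at no $p_i$. The
section by $h$ is unchanged, and the quartic threefold of $q_0$ is smooth at the $p_i$. Near $(q_0,h)$, the locus $\cD$ from the proof of Proposition
\ref{p:vanishing} has four smooth branches, one for each $p_i$. In the direction of $B$, the conormal of the $i$-th branch is evaluation at $p_i$. These
four conormals are independent because the $p_i$ are not coplanar. So the intersection of the branches is \'etale over the space of forms $q$, and the
component of the ten-nodal locus which contains it dominates that space.

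Hence, for general $q$, there is a point of $B$ at which four branches of $\Delta$ cross normally, and whose section is an equisingular deformation of the
determinantal one. Its blow-up $\widehat Z$ has $b_3=0$ by Example \ref{ex:symmetroid} and Lemma \ref{lem:hodge}. The four vanishing spheres are disjoint,
and Lemma \ref{lem:surgery} i)shows that they are linearly independent.

Suppose that they span a primitive sublattice. As $\Lambda$ is unimodular, intersection with them maps $\Lambda$ onto $\Z^4$. By Proposition
\ref{p:vanishing} and Lemma \ref{lem:surgery} ii), the group $H_2(\widehat Z,\Z)$ is then torsion-free, and so is $H^3(\widehat Z,\Z)$. This contradicts the
theorem of Artin and Mumford. Thus Lemma \ref{lem:local} applies.
\end{proof}

\begin{rem}\label{rem:enriques}
For $q=x_0^2+x_1x_2+x_3x_4$, the quartic factors as $(x_1x_2+x_0^2)(x_3x_4+x_0^2)$. The two quadrics meet in the four-nodal quartic del Pezzo surface, which
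is doubly covered by Enriques surfaces. The Laza--Sacc\`a--Voisin tenfold is a deformation of O'Grady's resolved moduli space of sheaves \cite{LSV}. By
analogy, we expect $X$ to be a deformation of a terminalization of the relative Prym variety \cite{ASF} attached to such a double cover. We have not proved
this, and nothing above depends on it.
\end{rem}

The next case is that of del Pezzo fourfolds of degree $1$. Their hyperplane sections would need eighteen nodes to have three-dimensional intermediate
Jacobians, if they are nodal and factorial. We do not know whether a Lagrangian fibration of type $\E_8$ over $\PP^3$ arises in this way.

\end{document}
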